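# The exponent 1/3 for anharmonic chains with a conservative noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider an infinite Fermi–Pasta–Ulam–Tsingou chain at fixed temperature and pressure, perturbed by random exchanges of neighbouring momenta and of neighbouring stretches. Neither the anharmonicity nor the noise is scaled. Assuming only that the sound waves are genuinely nonlinear, we prove that the Green–Kubo thermal conductivity with Laplace parameter $\lambda$ equals $\lambda^{-1/3+o(1)}$. We also prove that the two sound modes have dynamical exponent $3/2$ and that the heat mode has dynamical exponent $5/3$. These are the values predicted by nonlinear fluctuating hydrodynamics. The main tool is a resolvent estimate for the stochastic Burgers equation, with the Kardar–Parisi–Zhang exponent, which is uniform over all Wiener chaoses and all frequencies.

## 1. Introduction

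A long unpinned chain of anharmonic oscillators is believed to violate Fourier's law; see [LLP26] for a recent review. The predictions of Narayan and Ramaswamy [NR02], van Beijeren [vB12] and Spohn [S14, MS15] are precise. For a generic chain, the Green–Kubo integral up to time $t$ grows like $t^{1/3}$. The equilibrium correlations consist of two sound peaks of width $t^{2/3}$, in the Kardar–Parisi–Zhang (KPZ) class, and a heat peak of width $t^{3/5}$.

We study the chain
$$\dot r_x=p_{x+1}-p_x,\qquad \dot p_x=V'(r_x)-V'(r_{x-1}), \tag{1.1}$$
where $r_x$ is a stretch and $p_x$ a momentum. In the spirit of [BBO09], we add a local noise that conserves stretch, momentum and energy. It changes neither the Gibbs states nor the predictions above.

### Harmonic case

For quadratic $V$ the conductivity grows like $t^{1/2}$ [BBO09], and energy follows a $3/4$-fractional diffusion [JKO09, JKO15]. With a magnetic field, the phonon Boltzmann equation leads instead to a $5/6$-fractional diffusion [SSS19]. Cane [C22] described the transition between these two regimes. He also pointed out that, for systems with several conservation laws, Spohn's theory has been confirmed only in a few models. That problem is our starting point.

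### Anharmonic case

At fixed anharmonicity, [BBO09] gives an upper bound with the harmonic exponent $1/2$. For a lattice field with exponential interaction, Bernardin and Gonçalves [BG14] bound the exponent between $1/4$ and $1/2$. Doyon [D22] obtains one-sided bounds with the predicted exponents under clustering assumptions.

Scaling limits are known when the anharmonicity vanishes with the scale. The harmonic behaviour of the energy then persists [BGJS18, GH23], and the sound modes converge to stochastic Burgers equations [HO25]. With a single conservation law, the exponent $1/3$ is known for exclusion processes [BS10, QV07] and for the stochastic Burgers equation [BQS11].

### Contribution

We prove the predicted exponents at fixed anharmonicity:

| Quantity | Result |
|---|---|
| Thermal conductivity | $\lambda^{-1/3+o(1)}$ |
| Viscosity (when a second coupling is nonzero) | $\lambda^{-2/5+o(1)}$ |
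| Lifetime of a sound mode of wave number $k$ | $\lvert k\rvert^{-3/2+o(1)}$ |
| Lifetime of a heat mode of wave number $k$ | $\lvert k\rvert^{-5/3+o(1)}$ |

Thus a generic anharmonicity produces, in the microscopic dynamics, the same time scale $N^{5/3}$ that the magnetic field produces in the kinetic equation of [SSS19, C22].

The proof has three parts.

1. We show that the stochastic Burgers equation dissipates a disturbance of wavelength $d$ at rate $d^{-3/2}$, in the sense of an operator inequality. The reason is that, after a time slightly longer than $d^{3/2}$, a cell of length $d$ of the initial profile has a positive chance of being invisible.
2. We reduce the resolvent equation of the chain to that of three coupled inviscid Burgers equations. The errors are controlled by the Dirichlet form.
3. We show that all couplings between different modes are small, except the decay of heat into two sound waves. That coupling is treated separately and yields the exponent $5/3$.

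Several ingredients come from earlier work. The chaos expansion of the resolvent follows [LQSY04], and the comparison with a solvable model follows [QV07]. Commutators with the number operator are used as in [GP20]. The comparison with stationary profiles is that of [CP15], and coalescence was used for mixing in [SS22]. Our frequency weights are of Bourgain's type [B93].

The results have two limitations. We obtain exponents, but not the scaling functions. Moreover, our noise exchanges stretches as well as momenta, so the deterministic chain and the chain with momentum exchange alone are not covered.

### Structure of the paper

Sections 2 and 3 introduce the notation and the model. Section 4 collects the known results that we use. The theorems are stated in Section 5 and proved in Section 6. Intermediate results are proved in the appendices.

## 2. Notations

Throughout, $\lambda>0$ is small and $\varepsilon>0$ is small and fixed. We set
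$$M=\lceil\lambda^{-20}\rceil,\qquad \ell=\lceil\log M\rceil,\qquad R=\lambda^{-\varepsilon}.$$
We write $A\lesssim B$ if $A\le C\ell^C B$, where $C$ depends only on the model and on $\varepsilon$. **This notation hides powers of $\log(1/\lambda)$.** An integer $n$ is *moderate* if $n\lesssim1$. Scalar products are antilinear in the first argument.

Let $\mathcal F$ be the bosonic Fock space over $L^2(\mathbb R/M\mathbb Z)\otimes\mathbb C^3$. A particle has a type $a\in\{+,0,-\}$ and a momentum $p\in(2\pi/M)\mathbb Z$. The types $\pm$ are called sound and the type $0$ is called heat. We write $\psi_a(x)$ for the annihilation field, $\hat\psi_a(p)$ for its normalised Fourier modes, and $\mathbf 1$ for the vacuum. The *degree* is the number of particles, and $F_{\le n}$ is the part of $F$ of degree at most $n$.

Put $z_\pm=3/2$ and $z_0=5/3$. Given $\omega\in\mathbb R$ and the velocities $c_a$ of Section 3.2, define multiplication operators by sums over the particles:
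$$H=\sum p^2,\qquad H_s=\sum_{\rm sound}p^2,\qquad \Theta=\sum_{\rm heat}|p|^{5/3},\qquad \Omega=\sum c_ap-\omega,$$
$$W=\lambda+H_s^{3/4}+\Theta+H,\qquad Y=W+|\Omega|.$$
For a positive operator $B$, let $\|F\|_B=\|B^{1/2}F\|$ and $\|F\|_{B^*}=\|B^{-1/2}F\|$. We abbreviate $\|F\|_1=\|F\|_{\lambda+H}$. Finally,
$$\mathcal V^a_{bb'}=\int\psi_b^\dagger(x)\,\psi_{b'}^\dagger(x)\,\partial_x\psi_a(x)\,dx$$
splits a particle of type $a$ into particles of types $b$ and $b'$.

## 3. Microscopic dynamics

### 3.1. Deterministic dynamics

Let $V$ be a polynomial of even degree with positive leading coefficient. Fix a temperature $T>0$ and a pressure $P$. Replacing $V$ by $(V+Pr)/T$ and rescaling momenta and time, we may assume $T=1$ and $P=0$.

We first work on the ring $\mathbb Z/M\mathbb Z$. Put $e_x=p_x^2/2+V(r_x)$ and $f_x=V'(r_x)$. The Gibbs measure is the product measure proportional to $\prod_xe^{-e_x}dr_xdp_x$, and under it $\mathbb Ef_x=0$. The generator of (1.1) is the skew-adjoint operator
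$$A=\sum_xA_x,\qquad A_x=(p_{x+1}-p_x)\partial_{r_x}-f_x(\partial_{p_{x+1}}-\partial_{p_x}).$$
The currents of $r_x$, $p_x$ and $e_x$ are $-p_{x+1}$, $-f_x$ and $-p_{x+1}f_x$.

### 3.2. Normal modes

Let $\bar f_x$ be the orthogonal projection of $f_x$ on the span of the centred variables $r_x$ and $e_x$. Put $c=\|\bar f_0\|$ and $\sigma^2=\operatorname{Var}e_0$. Integration by parts gives $\operatorname{Cov}(f_0,r_0)=1$ and $\operatorname{Cov}(f_0,e_0)=0$. Hence $c>0$, and the modes
$$\phi_x^0=\frac{e_x-\mathbb Ee_x}{\sigma},\qquad \phi_x^\pm=\frac{p_x\mp\bar f_x/c}{\sqrt2}$$
are orthonormal. Let $J^a$ be the corresponding combinations of the currents, so that $A\phi_x^a=J^a_{x-1}-J^a_x$.

In the homogeneous Gibbs state where $\phi$ has mean $\rho\in\mathbb R^3$, the mean of $J^a$ is
$$c_a\rho^a+\sum_{b,b'}G^a_{bb'}\rho^b\rho^{b'}+O(|\rho|^3),\qquad c_\pm=\pm c,\quad c_0=0, \tag{3.1}$$
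with $G^a$ symmetric. Since $J^0_x=-p_{x+1}f_x/\sigma$, the only nonzero entries of $G^0$ are $G^0_{\pm\pm}=\pm c/(2\sigma)$. The symmetry $p\mapsto-p$ gives $G^+_{++}=G^-_{--}$. Our only assumption on the state is
$$G:=G^+_{++}\neq0. \tag{G}$$

This is genuine nonlinearity of the sound waves: the second derivative of the pressure with respect to the stretch, at constant entropy, is nonzero. It is the condition under which [S14] predicts the KPZ class. It holds, for example, for a strictly convex $\alpha+\beta$ chain with $\alpha\ne0$ at zero pressure and low temperature. It fails for even potentials at zero pressure.

### 3.3. Stochastic dynamics

Let $\nabla_x^pU$ and $\nabla_x^rU$ be the increments of $U$ under the exchanges $p_x\leftrightarrow p_{x+1}$ and $r_x\leftrightarrow r_{x+1}$. For fixed $\gamma_p,\gamma_r>0$, the generator is
$$L=A+S,\qquad S=\sum_x(\gamma_p\nabla_x^p+\gamma_r\nabla_x^r).$$
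The Dirichlet form is $\mathcal D(U)=-\langle U,SU\rangle$.

### 3.4. Correlation functions

Put $\hat J^a=J^a-c_a\phi^a$. An *observable* $w$ is a real linear combination of the $\phi^a$ and the $\hat J^a$. For $k\in(2\pi/M)\mathbb Z$, set
$$w[k]=M^{-1/2}\sum_xe^{ikx}w_x,\qquad C^M_w(k,t)=\langle w[k],e^{tL}w[k]\rangle .$$

**Lemma 3.1.** *There is a bounded function $C_w$ on $[-\pi,\pi]\times\mathbb R_+$ with the following property. For every ring size $M$, if $k'$ is the ring momentum nearest to $k$, then*
$$|C_w(k,t)-C^M_w(k',t)|\le C(1+t)^8/M.$$

*Proof.* See Appendix D.2. ∎

So $C_w$ is the correlation function of the infinite chain. The Green–Kubo integrals of the energy and momentum currents, with their conserved parts removed, are
$$\kappa(\lambda)=\int_0^\infty e^{-\lambda t}C_{\sigma \hat J^0}(0,t)\,dt,\qquad \zeta(\lambda)=\int_0^\infty e^{-\lambda t}C_{(\hat J^++\hat J^-)/\sqrt2}(0,t)\,dt.$$

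## 4. Review of previous results

### 4.1. Random exchanges

Cut the ring into blocks of lengths between $d$ and $2d$. Let $\mathsf S_d$ be the average over all permutations of the sites $(r_x,p_x)$ inside the blocks. The interchange process on a segment of length $d$ has spectral gap of order $d^{-2}$ [DS93]. Exchanging two sites is the product of our two exchanges. Hence
$$\|U-\mathsf S_dU\|^2\le Cd^2\,\mathcal D(U). \tag{4.1}$$

### 4.2. The stochastic Burgers equation

Let $X_t=(\eta_t^+,\eta_t^-)$ consist of independent stationary solutions, on $\mathbb R/M\mathbb Z$, of
$$\partial_t\eta^\pm=\Delta\eta^\pm-c_\pm\partial_x\eta^\pm-G\,\partial_x(\eta^\pm)^2+\sqrt2\,\partial_x\xi^\pm .$$
Their marginals are white noises. We identify $L^2$ of the stationary law with the part $\mathcal F_s$ of $\mathcal F$ without heat particles, so that $\eta^\pm=\psi_\pm+\psi_\pm^\dagger$. Let $\mathcal L$ be the generator of $X$, and put
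$$\mathcal N=G\sum_{a=\pm}\big(\mathcal V^a_{aa}-(\mathcal V^a_{aa})^*\big),\qquad \mathcal A_0=i\Omega+\mathcal N .$$
We use the following facts.

**(B1)** The time-reversed process solves the same equations with opposite signs of $c_\pm$ and $G$. For $U$ in the domain of $\mathcal L$,
$$\langle U,HU\rangle\le-\operatorname{Re}\langle U,\mathcal LU\rangle,\qquad(\mathcal L-i\omega)U=(-H+\mathcal A_0)U .$$
The identity holds against every $F$ of finite degree with $\|F\|_1<\infty$. Indeed, these statements hold for the resolvents of the spectral Galerkin approximations, and they pass to weak limits. The approximations converge to $X$ by [GJ13, GP18]. See also [GP20].

**(B2)** Let $\partial_xh_t=-G\eta^+_t$. Up to a deterministic translation and an additive constant,
$$e^{h_t(x)}=\int_{\mathbb R}e^{h_0(y)}Z_t(y,x)\,dy$$
[GP18]. Here $Z$ is the fundamental solution of $\partial_tZ=\Delta Z+\sqrt2|G|Z\xi$ with periodic noise. It is positive and continuous. For $y<y'$, the ratio $Z_t(y',x)/Z_t(y,x)$ is nondecreasing in $x$; this follows from [KM59] by smoothing the noise. By shear invariance of the noise, the law of $Z_t(y,x)e^{(x-y)^2/4t}$, as a process in either variable, does not depend on the other variable. The same properties hold for noise on the line.

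**(B3)** On the line, let $\mathsf B$ be an independent two-sided Brownian motion of variance $G^2$, and set $\mathfrak h(y)=\log\int Z_t(y,x)e^{\mathsf B(x)}dx$. Then $\mathfrak h-\mathfrak h(0)$ has the law of $\mathsf B$ [BG97], and $\operatorname{Var}\mathfrak h(0)\le Ct^{2/3}$ for large $t$ [BQS11]. Also, for some $C$, $\mathbb P(Z_t(y,0)\ge e^{-Ct})\to1$ as $t\to\infty$, uniformly in $|y|\le t$ [ACQ11].

## 5. Statement of the results

We assume (G) from now on.

### 5.1. Green–Kubo integrals

**Theorem 5.1.** *For every $\delta>0$ and all sufficiently small $\lambda$,*
$$\lambda^{-1/3+\delta}\le\kappa(\lambda)\le\lambda^{-1/3-\delta}.$$
*Moreover $\zeta(\lambda)\le\lambda^{-2/5-\delta}$. If $G^+_{00}\ne0$, then also $\zeta(\lambda)\ge\lambda^{-2/5+\delta}$.*

*Proof.* See Section 6.3. ∎

### 5.2. Sound and heat peaks

**Theorem 5.2.** *Let $a\in\{+,0,-\}$ and $\delta\in(0,1)$.*

*i) As $k\to0$,*
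$$\sup_{0\le t\le|k|^{-z_a+\delta}}\big|C_{\phi^a}(k,t)-e^{ic_akt}\big|\longrightarrow0.$$

*ii) For all sufficiently small $\lambda$, all $|k|\le\pi$ and all $|\omega|\le2c|k|$,*
$$\Big|\int_0^\infty e^{-(\lambda+i\omega)t}C_{\phi^a}(k,t)\,dt\Big|\le\frac{\lambda^{-\delta}}{\lambda+|k|^{z_a}+|\omega-c_ak|}.$$

*Proof.* See Section 6.3. ∎

By i), the mode is transported without loss on time scales $|k|^{-z}$ with $z<z_a$. By ii), its Abel mean on a time scale $|k|^{-z}$ with $z>z_a$ tends to zero, in every frame of speed at most $2c$. Thus the dynamical exponents are $3/2$, $5/3$ and $3/2$.

### 5.3. A resolvent estimate for the stochastic Burgers equation

**Theorem 5.3.** *Let $W_\mu=\mu+H^{3/4}+H$ on $\mathcal F_s$. There is $C=C(G)$ such that, for all $\mu\ge\lambda$ and all $\omega\in\mathbb R$,*
$$\big\|W_\mu^{1/2}(\mu+i\omega-\mathcal L)^{-1}W_\mu^{1/2}\big\|\le C\ell^C .$$

*Proof.* See Section 6.1. ∎

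The constant does not depend on the degree. This will be essential.

## 6. Proof of Theorem 5.1, Theorem 5.2 and Theorem 5.3

### 6.1. Proof of Theorem 5.3

For $U\in\mathcal F_s$ with $\|U\|_1<\infty$, put
$$\mathcal X^2=\|U\|_1^2+\sup_{d>0}d^{-3/2}\langle U,\min(1,d^2H)U\rangle,\qquad \mathcal E=\sup_{t>0}\frac1t\,\mathbb E|U(X_t)-e^{i\omega t}U(X_0)|^2 .$$
Note that $\mathcal X<\infty$ and that $\|1_{H>E}U\|^2\le E^{-3/4}\mathcal X^2$ for every $E>0$. We first prove
$$\mathcal X^2\le C\ell^{12}\big(\|U\|_1^2+\mathcal E\big). \tag{6.1}$$

The values $d\le1$ and $d\ge\lambda^{-2/3}$ contribute at most $\|U\|_1^2$ to the supremum. It therefore suffices to consider $1\le d\le2\lambda^{-2/3}$ with $M/d$ an integer. Set
$$n=\ell^4,\qquad D=nd,\qquad t=\ell^6D^{3/2}=\ell^{12}d^{3/2}.$$

**Lemma 6.1.** *For every $B>0$ there is $c_B>0$ such that, for small $\lambda$, the two inequalities*
$$\int_{\pm D}^{\pm D+d}Z_t(y,0)\,dy\ \ge\ e^{B\sqrt D}\int_0^dZ_t(y,0)\,dy$$
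*hold simultaneously with probability at least $c_B$.*

*Proof.* See Appendix D.1. ∎

Write $\eta=\eta^+$ and cut the torus into cells $I_i=[id,(i+1)d)$. Let $\mathcal G$ be generated by $\eta^-$ and the cell integrals $\eta(1_{I_i})$, and let $\Pi=\mathbb E[\,\cdot\,|\mathcal G]$. Let $h$ be the primitive of $-G\eta$ vanishing at $0$, and let $\bar h$ be its linear interpolation between grid points. The bridges $h-\bar h$ on the different cells are independent of each other and of $\mathcal G$.

*Step 1: atypical profiles.* Let $g$ be real with mean zero, and let $\tilde g$ be a primitive of $g$. The operator $\psi_+(g)$ preserves the range of $1_{H\le E}$, and has norm at most $\|\tilde g\|\sqrt E$ there. Since
$$e^{s\eta(g)}=e^{s^2\|g\|^2/2}e^{s\psi_+^\dagger(g)}e^{s\psi_+(g)},$$
the exponential Markov inequality gives
$$\mathbb E\Big[|1_{H\le E}U|^2;\ |\eta(g)|>2\|\tilde g\|\sqrt E+y\|g\|\Big]\le2e^{-y^2/2}\|U\|^2. \tag{6.2}$$

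Fix a large constant $K$. Call a configuration

- *regular* if $|\eta(1_{I_i})-\eta(1_{I_j})|\le5K\sqrt D$ whenever $|i-j|\le2n$;
- *tame* if $|\eta(g)|\le3\ell+m$ for every normalised Haar function $g$ of generation $m\ge0$ inside a cell.

Regularity is $\mathcal G$-measurable. Tameness depends only on the bridges, and it implies $|h-\bar h|\le C\ell\sqrt d$.

For regularity, apply (6.2) with $E=K^2/d^2$ and $y=\ell$. For tameness, apply it with $E=\ell^2/d^2$ and $y=\ell+m$. A union bound and the estimate on $1_{H>E}U$ give
$$\mathbb E[|U|^2;\text{not regular}]\le CK^{-3/2}d^{3/2}\mathcal X^2,\qquad \mathbb E[|U|^2;\text{not tame}]\le C\ell^{-3/2}d^{3/2}\mathcal X^2. \tag{6.3}$$

*Step 2: hidden cells.* For $i\in\mathbb Z$, let $\mathsf Z_i(x)=\int_{I_i}e^{\bar h(y)}Z_t(y,x)\,dy$. Call the cell $i$ *hidden* if
$$\mathsf Z_i(x)\le e^{-\sqrt D}\big(\mathsf Z_{i-n}(x)+\mathsf Z_{i+n}(x)\big)\quad\text{for all }x\in\mathbb R .$$
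This event depends only on $\mathcal G$ and on the driving noise. Call the cell *convex* if $h(id+D)+h(id-D)\ge2h(id)$.

We claim that, given a regular grid configuration, each convex cell is hidden with probability at least some $c(K)>0$. By (B2), $\mathsf Z_{i+n}/\mathsf Z_i$ increases with $x$ and $\mathsf Z_{i-n}/\mathsf Z_i$ decreases. It is thus enough that both ratios exceed $e^{\sqrt D}$ at one point.

Take $i=0$, and let $s=(h(D)-h(-D))/(2D)$. By regularity and convexity, $\bar h(y)-sy$ is at most $CK\sqrt D$ on $I_0$, and at least $-CK\sqrt D$ on $I_{\pm n}$. By shear invariance, $Z_t(\cdot,-2st)$ has the law of a constant multiple of $e^{-sy}Z_t(y,0)$. Lemma 6.1, used at the point $x=-2st$, proves the claim.

*Step 3: coupling.* Obtain $X_0'$ from $X_0$ by resampling the bridges in all hidden cells. Then $X_0'$ has the stationary law and is independent of the driving noise. Run both configurations with that noise.

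If both are tame, summing over the hidden cells gives
$$|e^{h_t(x)}-e^{h'_t(x)}|\le2e^{2C\ell\sqrt d-\sqrt D}\,e^{h_t(x)}.$$
Since $\sqrt D=\ell^2\sqrt d$, we get $\|h_t-h'_t\|_\infty\le M^{-1}$.

Now run the Ornstein–Uhlenbeck dynamics with generator $-H$ for unit time, from $X_t$ and from $X'_t$. The two Gaussian laws differ by a shift of Cameron–Martin norm at most $C\|h_t-h_t'\|_{L^2}=o(1)$. They can therefore be coupled to agree with probability at least $1/2$. By stationarity,
$$\mathbb E\big[|U(X_t)-U(X'_t)|^2;\text{both tame}\big]\le C\langle U,(1-e^{-H})U\rangle\le C\|U\|_1^2 .$$
If $X_0'$ is not tame, then either $X_0$ is not tame or one of the fresh independent bridges is not. With (6.3), we conclude that
$$\mathbb E|U(X_0)-U(X_0')|^2\le C\big(t\mathcal E+\|U\|_1^2+\ell^{-3/2}d^{3/2}\mathcal X^2\big). \tag{6.4}$$

Given $\mathcal G$, write the Hoeffding decomposition $U=\sum_IU_I$ with respect to the bridges, where $I$ runs over sets of cells. The left side of (6.4) equals
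$$2\sum_I\mathbb E\big[|U_I|^2\ \mathbb P(I\text{ contains a hidden cell}\mid\mathcal G)\big].$$
The same argument applies to the time-reversed process, for which $h$ becomes $-h$. Every cell is convex for $h$ or for $-h$. Using (6.3) on the irregular event, we obtain
$$d^{-3/2}\|U-\Pi U\|^2\le\big(CK^{-3/2}+C_K\ell^{-3/2}\big)\mathcal X^2+C_K\big(\ell^{12}\mathcal E+\|U\|_1^2\big). \tag{6.5}$$

*Step 4: two grids.* Let $\Pi'$ correspond to the grid shifted by $d/2$. The projections $\Pi$ and $\Pi'$ are the second quantisations of the cell averages $\pi$ and $\pi'$. Two points at distance less than $d/2$ share a cell in one of the grids. Hence
$$\|g\|^2-\|\pi'\pi g\|^2\ge\frac{1}{Cd}\iint_{|x-y|<d/2}|g(x)-g(y)|^2\,dx\,dy\ge \frac1{C'}\sum_p\min(1,d^2p^2)|\hat g(p)|^2 .$$
Second quantisation preserves the order of positive contractions. Therefore, with $H_+$ the part of $H$ due to $\eta^+$,
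$$\langle U,\min(1,d^2H_+)U\rangle\le C\big(\|U\|^2-\|\Pi'\Pi U\|^2\big)\le C'\big(\|U-\Pi U\|^2+\|U-\Pi'U\|^2\big).$$
The same holds for $\eta^-$. Insert (6.5), take the supremum over $d$, and choose first $K$ large and then $\lambda$ small. This proves (6.1).

*Step 5: the resolvent.* A dyadic decomposition gives $\langle U,H^{3/4}U\rangle\le C\ell\mathcal X^2$. Let $\mathcal R_s=(s+i\omega-\mathcal L)^{-1}$ and $U=\mathcal R_sg$, where $s\ge\mu$. Then
$$\mathcal E\le2\|U\|\,\|(i\omega-\mathcal L)U\|\le4\|g\|^2/s.$$
By (B1), also $\|U\|^2_{s+H}\le\|g\|^2/s$. So (6.1) gives $\|W_\mu^{1/2}\mathcal R_s\|\le C\ell^Cs^{-1/2}$, and the same holds for $\mathcal R_s^*$. Finally,
$$\mathcal R_\mu=\mathcal R_{\mu+1}+\int_\mu^{\mu+1}\mathcal R_s^2\,ds .$$
The first term is bounded by (B1), since $W_\mu\le2(\mu+1+H)$. The integral costs one more logarithm. ∎

### 6.2. The effective equation

Define the skew-symmetric operator
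$$\mathcal A=i\Omega+\sum_{a,b,b'}G^a_{bb'}\big(\mathcal V^a_{bb'}-(\mathcal V^a_{bb'})^*\big).$$
To each observable we associate, by linearity, a generalised Fock vector:
$$\phi^a[k]^\sharp=\hat\psi_a^\dagger(k)\mathbf 1,\qquad \hat J^a[k]^\sharp=M^{-1/2}\sum_{b,b'}G^a_{bb'}\int e^{ikx}\psi_b^\dagger(x)\psi_{b'}^\dagger(x)\,dx\ \mathbf 1 .$$
Call a vector *smooth* if all its particles have momentum at most $1/R$ in modulus.

**Proposition 6.2.** *Let $N\ge\ell$ be moderate, let $k\in[-\pi,\pi]$ be a ring momentum, and let $|\omega|\le2c|k|$. For an observable $w$, put*
$$g=w[k],\qquad U=(\lambda+i\omega-L)^{-1}g,\qquad \mathsf D^2=1+\operatorname{Re}\langle g,U\rangle .$$
*There is a smooth $u\in\mathcal F$ of degree at most $N$ such that:*

*i) $\|u\|_1\lesssim\mathsf D$;*

*ii) $|\langle F,\mathcal Au+g^\sharp\rangle|\lesssim R\mathsf D\|F\|_1$ for every $F$ of degree at most $N/2$;*

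*iii) $|\langle w'[k],U\rangle-\langle w'[k]^\sharp,u\rangle|\lesssim R\mathsf D$ for every fixed observable $w'$.*

*Proof.* See Appendix A. ∎

We now estimate the vertices of $\mathcal A$. The operator $\mathcal V^a_{bb'}$ replaces a momentum $k$ by $p$ and $k-p$, with amplitude $ikM^{-1/2}$. Let $Y_{\rm in}$ and $Y_{\rm out}$ be the values of $Y$ before and after. Symmetrisation is a contraction that commutes with $Y$. Hence, in moderate degree,
$$\|\mathcal V^a_{bb'}F\|_{Y^*}^2\lesssim\sup\Big(\frac{k^2\,\mathsf I}{Y_{\rm in}}\Big)\|F\|_Y^2,\qquad \mathsf I=\frac1M\sum_p\frac1{Y_{\rm out}}. \tag{6.6}$$
The same bound holds when the vertex is restricted to any set of momenta.

If $b\ne b'$, then $\Omega_{\rm out}$ is an affine function of $p$ with nonzero slope. If $b=b'$, then $\Omega_{\rm out}=\Omega_{\rm in}+(c_b-c_a)k$. Therefore
$$\mathsf I\lesssim1\quad(b\ne b'),\qquad\mathsf I\lesssim\big(\lambda+|k|^{z_b}+|\Omega_{\rm out}|\big)^{1/z_b-1}\quad(b=b'). \tag{6.7}$$

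Let $|k|\le1$. If $b\ne b'$, the ratio in (6.6) is $\lesssim|k|^{1/3}$. If $b=b'\ne a$, one of $|\Omega_{\rm in}|$ and $|\Omega_{\rm out}|$ is at least $c|k|/2$. In the first case the ratio is again $\lesssim|k|^{1/3}$. In the second case we get:

| Vertex | Bound on $k^2\mathsf I$ | Bound on the ratio |
|---|---|---|
| $\pm\to\mp\mp$ | $\lvert k\rvert^{5/3}$ | $\lvert k\rvert^{1/6}$ |
| $\pm\to00$ | $\lvert k\rvert^{8/5}$ | $\lvert k\rvert^{1/10}$ |
| $0\to\pm\pm$ | $\lvert k\rvert^{5/3}$ | $\lvert k\rvert^{5/3}/Y_{\rm in}$ |

Only the last line is not small. We isolate its resonant part. For dyadic $q$, let $\Pi_q$ project on the configurations that satisfy $Y\le q^{3/2}$ and contain a heat particle with $q\le|k|<2q$. Note that $\Pi_q=0$ unless $q\ge\lambda^{2/3}$. Let $\mathcal P_q^\pm$ be the part of $\mathcal V^0_{\pm\pm}\Pi_q$ in which the splitting particle has $q\le|k|<2q$. For $q\le2/R$,
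$$\|\mathcal P_q^\pm F\|_{Y^*}\lesssim q^{5/6}\|\Pi_qF\|. \tag{6.8}$$
Write
$$\mathcal A=\mathcal A_0+\mathcal P-\mathcal P^*+\mathcal A_1,\qquad\mathcal P=\sum_{q\le2/R}\sum_\pm G^0_{\pm\pm}\mathcal P_q^\pm .$$
When a vertex or its adjoint acts on a smooth vector, we have $|k|\le2/R$. Since $G^0_{00}=0$, the estimates above give, for smooth $u$ and moderate $n$,
$$\|(\mathcal A_1u)_{\le n}\|_{Y^*}\lesssim R^{-1/20}\|u_{\le n+1}\|_Y. \tag{6.9}$$

The remaining terms are handled by the next two propositions.

**Proposition 6.3.** *Let $\mathsf T_\pm=\lambda+\Theta+H\pm\mathcal A_0$. For every moderate $n$ there is a moderate $n'$ such that, for all $\omega$ and $F$,*
$$\|F_{\le n}\|_Y\lesssim\|(\mathsf T_\pm F)_{\le n'}\|_{Y^*}+\lambda^{10}\|F_{\le n'+1}\|_Y .$$

*Proof.* See Appendix B. ∎

**Proposition 6.4.** *For every moderate $n$ there is a moderate $n'$ such that every smooth $u$ of finite degree satisfies*
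$$\|u_{\le n}\|_\Theta+\|(\mathcal Pu)_{\le n}\|_{Y^*}+\|(\mathcal P^*u)_{\le n}\|_{Y^*}\lesssim\|u\|_1+\|(\mathcal Au)_{\le n'}\|_{Y^*}+R^{-1/50}\|u_{\le n'}\|_Y .$$

*Proof.* See Appendix C. ∎

We combine them through the identity
$$\mathsf T_+u=\mathcal Au+(\lambda+H)u+\Theta u-\mathcal Pu+\mathcal P^*u-\mathcal A_1u .$$
With (6.9), they show that for every moderate $n$ there is a moderate $n''$ with
$$\|u_{\le n}\|_Y\lesssim\|u\|_1+\|(\mathcal Au)_{\le n''}\|_{Y^*}+R^{-1/50}\|u_{\le n''}\|_Y .$$
Iterate $\lceil50/\varepsilon\rceil$ times, starting from $n=3$. For bounded $\omega$, the last remainder is controlled by $\|u_{\le n''}\|_Y\lesssim\lambda^{-1/2}\|u\|_1$. We obtain a moderate $N\ge\ell$ such that all smooth $u$ of degree at most $N$ satisfy
$$\|u_{\le3}\|_Y\lesssim\|u\|_1+\|(\mathcal Au)_{\le N/2}\|_{Y^*}. \tag{6.10}$$

### 6.3. Proof of Theorem 5.1 and Theorem 5.2

By Lemma 3.1, it suffices to work on the ring of size $M$ with a ring momentum $k$. Changing $\omega$ by $O(1/M)$ is also harmless.

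Use Proposition 6.2 with the $N$ of (6.10), and put $\Gamma=1+\|g^\sharp\|_{Y^*}$. Items i) and ii) give $\|u_{\le3}\|_Y\lesssim R\mathsf D+\Gamma$. Item iii) then gives
$$\mathsf D^2\le1+|\langle g,U\rangle|\lesssim\Gamma(R\mathsf D+\Gamma).$$
Consequently
$$\mathsf D\lesssim R\Gamma,\qquad\|u_{\le3}\|_Y\lesssim R^2\Gamma,\qquad|\langle g,U\rangle|\lesssim R^2\Gamma^2. \tag{6.11}$$

*Upper bounds.* Take $k=\omega=0$. By (6.7), $\Gamma^2\lesssim\lambda^{-1/3}$ for the energy current, whose Fock vector has no heat particle. For the momentum current, $\Gamma^2\lesssim\lambda^{-2/5}$. For $w=\phi^a$ and general $k,\omega$,
$$\Gamma^2\lesssim(\lambda+|k|^{z_a}+|\omega-c_ak|)^{-1}.$$
Since $\varepsilon$ is arbitrary, (6.11) proves the upper bounds in Theorem 5.1 and Theorem 5.2 ii).

For the remaining statements, we record the following consequence of (6.7). When $\Omega_{\rm in}=0$, every vertex of $\mathcal A$ that splits a particle $(a,k)$ satisfies $k^2\mathsf I\lesssim\gamma_a(k)$, where
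$$\gamma_\pm(k)=k^2\lambda^{-1/3}+|k|^{8/5},\qquad\gamma_0(k)=|k|^{5/3}. \tag{6.12}$$

*Lower bounds in Theorem 5.1.* Let $Q_a(\theta)$ be the unit vector made of two particles of type $a$, with momenta $(p,-p)$ and constant amplitude on $|p|\le\theta$. Take $k=\omega=0$. Choose $a=+$ for the energy current and $a=0$ for the momentum current. In the second case, the coefficient of the heat pair in $g^\sharp$ is $\sqrt2\,G^+_{00}\neq0$.

Put $\theta=R^{-9}\lambda^{1/z_a}$ and $Q=Q_a(\theta)$. Then $|\langle Q,g^\sharp\rangle|\gtrsim\theta^{1/2}$ and $\|Q\|_1\lesssim\lambda^{1/2}$. The operator $\Omega$ and the merging vertices vanish on $Q$. By (6.12),
$$\|\mathcal AQ\|_{Y^*}^2\lesssim\gamma_a(\theta)\lesssim R^{-15}\lambda .$$
Apply Proposition 6.2 ii) to $Q$, and use (6.11) with $\Gamma^2\lesssim\lambda^{1/z_a-1}$:
$$\theta^{1/2}\lesssim R\mathsf D\lambda^{1/2}+\|\mathcal AQ\|_{Y^*}\|u_{\le3}\|_Y\lesssim R\mathsf D\lambda^{1/2}+R^{-1}\theta^{1/2}.$$
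The last term is absorbed. Thus $\mathsf D^2\gtrsim R^{-11}\lambda^{1/z_a-1}$, which completes the proof of Theorem 5.1.

*Proof of Theorem 5.2 i).* Take $g=\phi^a[k]$, $\omega=c_ak$ and $\lambda=|k|^{z_a-\delta}$. We have
$$(A-i\omega)g=(e^{ik}-1)\hat J^a[k]+O(k^2)g,\qquad\|Sg\|\le Ck^2 .$$
Pair the equation for $U$ with $g$. By Proposition 6.2 iii), (6.11) and (6.12),
$$|\lambda\langle g,U\rangle-1|\lesssim\frac{k^2}\lambda+R^2\lambda^{-1/2}\big(|k|+\gamma_a(k)^{1/2}\big).$$
If $\varepsilon$ is small compared with $\delta$, the right side is bounded by a positive power of $|k|$. Since $\|\lambda U\|\le1$, it follows that $\|\lambda U-g\|\to0$. Finally $(i\omega-L)\lambda U=\lambda(g-\lambda U)$, so
$$\|e^{t(L-i\omega)}g-g\|\le(2+\lambda t)\|\lambda U-g\|\longrightarrow0$$
uniformly for $t\le1/\lambda$. ∎

## Appendix A. Proof of Proposition 6.2

The equation for $U$ gives $\lambda\|U\|^2+\mathcal D(U)\le\mathsf D^2$.

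Let $\mathcal C$ be the space of centred functions of one site that are polynomial in $p$ and smooth in $r$, with all derivatives of polynomial growth. For a finite-dimensional $\mathfrak E\subset\mathcal C$ containing the $\phi^a$, let $\mathcal K(\mathfrak E,n)$ be spanned by the products of at most $n$ functions of $\mathfrak E$, placed at distinct sites. These sites are called *occupied*. All spaces $\mathfrak E$ below are independent of $\lambda$.

For moderate $n$ and a suitable $\mathfrak E'$, the operator $A$ maps $\mathcal K(\mathfrak E,n)$ into $\mathcal K(\mathfrak E',n+1)$, and
$$\|A\Psi\|^2+\mathcal D(\Psi)\lesssim\|\Psi\|^2 . \tag{A.1}$$
Indeed, $A_x$ kills the products in which $x$ and $x+1$ are both empty. Being skew, it never produces such a product. Each product is therefore involved in at most $2n+2$ of the terms $A_x$. The same holds for the exchanges.

### A.1. Local Gibbs states

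For small $\rho\in\mathbb R^3$, let
$$\mathsf e(\rho)=\frac{e^{\beta(\rho)\cdot\phi}}{\mathbb Ee^{\beta(\rho)\cdot\phi}},$$
where the analytic function $\beta$ is determined by $\mathbb E[\phi\,\mathsf e(\rho)]=\rho$. Then $\mathsf e(\rho)=1+\rho\cdot\phi+O(|\rho|^2)$, and the remainder is orthogonal to $1$ and to $\phi$. For a profile $(\rho_x)$, put $\mathsf e_\rho=\prod_x\mathsf e(\rho_x)$.

Let $\mathcal S$ be the space of smooth vectors of degree at most $N$ and total momentum $k$. We identify their kernels, isometrically, with their restrictions to the lattice. Define the linear map $\mathcal I$ by the identity of power series
$$\mathcal I\big(e^{\psi^\dagger(\rho)}\mathbf 1\big)=\mathsf e_\rho .$$
The component of $\mathcal IF$ along products of the $\phi^a$ at distinct sites is exactly the off-diagonal part of the kernel of $F$.

**Lemma A.1.** *For $F,F'\in\mathcal S$ and every fixed observable $w$:*

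*i) $\|\mathcal IF\|\lesssim\|F\|$ and $\mathcal D(\mathcal IF)^{1/2}+\|(A-i\omega)\mathcal IF\|\lesssim\|F\|_1$;*

*ii) $|\langle\mathcal IF',(A-i\omega)\mathcal IF\rangle-\langle F',\mathcal AF\rangle|\lesssim\|F'\|_1\|F\|_1$;*

*iii) $|\langle w[k],\mathcal IF\rangle-\langle w[k]^\sharp,F\rangle|\lesssim\|F\|_1$;*

*iv) for a suitable $\mathfrak E$, the orthogonal projection $\mathsf P$ on $\mathcal K(\mathfrak E,N)$ satisfies $\|\mathcal IF-\mathsf P\mathcal IF\|\lesssim\lambda\|F\|$.*

*Proof.* Decompose the vectors dyadically according to their largest momentum, putting all momenta below $\lambda^{1/2}$ in one shell. There are $\lesssim1$ shells. We may thus assume that $F$ and $F'$ lie in shells $K$ and $K'$. Conservation of total momentum gives $|\omega|\lesssim\min(K,K')$.

Suppose that an operator $B$ satisfies $\mathbb E[\mathsf e_\mu B\mathsf e_\rho]=b(\mu,\rho)\,e^{\sum_x\mu_x\cdot\rho_x}$. Then $\mathcal I^*B\mathcal I$ is the normally ordered operator with symbol $b$.

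A *vertex* is a sum over $x$ of a monomial with $i\ge1$ factors $\rho$ and $o\ge1$ factors $\mu$, all near $x$. On kernels with momenta at most $K$, restriction of $i$ variables to the diagonal has norm at most $(CK)^{(i-1)/2}$. Selecting a particle costs at most $N^{1/2}$. Hence a product of vertices has norm at most
$$\prod_{\rm vertices}(CN)^{i+o}K^{(i-1)/2}K'^{(o-1)/2}. \tag{A.2}$$
Each discrete gradient on a factor $\rho$ or $\mu$ adds a factor $K$ or $K'$. Our symbols have analytic coefficients, and $K,K'\le2/R$. So the resulting series converge geometrically.

The symbol of the identity is $\exp\sum_x\Phi(\mu_x,\rho_x)$, where every monomial of $\Phi$ has $i,o\ge2$. Hence $\mathcal I^*\mathcal I-1$ has norm $\lesssim(KK')^{1/2}$. This gives the first bound in i).

Write $\beta_x=\beta(\rho_x)$ and $\beta'_x=\beta(\mu_x)$, and let $\mathbb E_\beta$ be the expectation in the product state tilted by $\beta$. We have
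$$A\mathsf e_\rho=\sum_x(\beta_{x+1}-\beta_x)\cdot J_x\,\mathsf e_\rho ,$$
and this has mean zero. The symbol of $A$ is therefore
$$e^{\sum_x\Phi(\mu_x,\rho_x)}\sum_x(\beta_{x+1}-\beta_x)\cdot\big(\mathbb E_{\beta+\beta'}J_x-\mathbb E_\beta J_x\big). \tag{A.3}$$

Apart from the exponential factor, the symbol of $A^*A$ consists of a local covariance term and of the product of the sum in (A.3) with its transpose. Each term has a gradient on a factor $\rho$ and a gradient on a factor $\mu$. The same is true for $S$, since the exchanges at $x$ fix $\mathsf e_\rho$ when $\rho_x=\rho_{x+1}$. Now (A.2) proves i).

We turn to ii). The symbol (A.3) is antisymmetric in each total degree. By (3.1), its terms of type $\rho\mu$ and $\rho\mu\mu$ are lattice versions of the transport term and of $\sum G^a_{bb'}\mathcal V^a_{bb'}$. The lattice corrections carry a second gradient, and are $\lesssim KK'$. Antisymmetry identifies the terms $\rho\rho\mu$ with the negative adjoints.

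For the terms of total degree at least four, antisymmetry allows us to assume $K\le K'$. The gradient in (A.3) gives a factor $K$, and (A.2) gives at least one full factor $K'$. Finally, $\omega(\mathcal I^*\mathcal I-1)$ also has norm $\lesssim KK'$. This proves ii).

For iii), expand $\mathbb E[w_x\mathsf e_\rho]$. The terms not contained in $w[k]^\sharp$ have a gradient or at least three factors $\rho$. They are bounded as in (A.2).

For iv), let $\mathfrak E$ contain the nonconstant Taylor coefficients of $\mathsf e(\rho)$ up to order $m$. The symbols of $1$ and of $\mathsf P$ then differ only through vertices with $i,o>m$. Take $m>2/\varepsilon$. ∎

### A.2. Construction of $u$

Let $d=N^2$. For $m\le N$ and distinct sites $x_1,\dots,x_m$, put
$$v_m(x_1,a_1;\dots;x_m,a_m)=\mathbb E\big[\phi_{x_1}^{a_1}\cdots\phi_{x_m}^{a_m}\,\mathsf S_dU\big].$$
This depends on the sites only through their blocks, and we extend it accordingly to coinciding sites. In any product of blocks, at least half of the configurations have distinct sites. So $\|v\|\le C\|U\|$.

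Moving one particle to the next block changes $v_m$ by an average of coefficients of $U-U^{x,x'}$. Here $U^{x,x'}$ is $U$ with the sites $x$ and $x'$ exchanged, and $|x-x'|\le4d$. Such an exchange is a product of at most $8d$ neighbouring ones. By Cauchy–Schwarz, the discrete gradient of $v$ therefore has squared norm $\lesssim\mathcal D(U)$.

Let $u$ be the orthogonal projection of $v$ on $\mathcal S$. Then $\|u\|_1\lesssim\mathsf D$, which is item i) of the proposition.

Put $U^\perp=U-\mathcal Iu$. Let $\alpha(\mathfrak E,n)$ be the norm of its projection on $\mathcal K(\mathfrak E,n)$. The Fourier cutoff removes from $v$ a vector of norm $\lesssim R\mathsf D$, and $U$ has total momentum $k$. With (4.1), this gives
$$\alpha(\operatorname{span}\phi,N)\lesssim R\mathsf D. \tag{A.4}$$
Lemma A.1 i), (A.1) and the equation for $U$ also give, for $\Psi\in\mathcal K(\mathfrak E,n)$,
$$\lambda\|U^\perp\|^2+\mathcal D(U^\perp)\lesssim\mathsf D^2,\qquad|\langle(A-i\omega)\Psi,U^\perp\rangle|\lesssim\mathsf D\|\Psi\|. \tag{A.5}$$

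### A.3. Elimination of the fast variables

**Lemma A.2.** *For every $\mathfrak E$ and every $n\le N/2+1$, we have $\alpha(\mathfrak E,n)\lesssim R\mathsf D$.*

*Proof.* We start with an algebraic fact. A *pair function* is a finite sum of products of a function in $\mathcal C$ at site $0$ and a function in $\mathcal C$ at site $1$. Call $w\in\mathcal C$ *removable* if $w_0=AB+B'+B''$, where $B$ and $B'$ are pair functions and $B''$ is a sum of exchange increments on the bond $(0,1)$. We claim that every $w\in\mathcal C$ orthogonal to $\phi$ is removable.

- A product of a centred function of $r$ and a centred function of $p$ is removable. Exchanging the momenta turns it into a pair function.
- A centred function of $r$ can be written as $w=fh-h'$, where $h(r)=e^{V(r)}\int_r^\infty we^{-V}$. This $h$ is smooth, with derivatives of polynomial growth. For $B=(h(r_0)-\mathbb Eh)p_1$,
$$AB=-w(r_0)+(\mathbb Eh)f_0+(\mathbb Eh')(p_1^2-1)+\text{a pair function}.$$
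- Let $\mathsf H_m$ be the monic Hermite polynomials. For $m\ge3$ and $B=(r_0-\mathbb Er_0)\mathsf H_{m-1}(p_1)$, we have $AB=\mathsf H_m(p_1)+\text{a pair function}$.

So, modulo removable functions, $\mathcal C$ is spanned by $p$, $f$ and $p^2-1$. Removable functions are orthogonal to the three conserved sums $\sum_x\phi_x^a$. The claim follows by counting dimensions.

Next, call $\Psi\in\mathcal K(\mathfrak E,n)$ a *contact state* if each of its products has two occupied sites at distance at most $2$. After a uniform permutation inside blocks of length about $R$, a set of $n$ sites has this property with probability at most $Cn^2/R$. So the contact part of $\mathsf S_R\Psi$ carries at most this fraction of its squared norm. Since $\|\mathsf S_R\Psi\|^2=\langle\mathsf S_R\Psi,\Psi\rangle$, we get $\|\mathsf S_R\Psi\|\lesssim R^{-1/2}\|\Psi\|$. By (4.1) and (A.5),
$$|\langle\Psi,U^\perp\rangle|\lesssim\big(R\mathsf D+R^{-1/2}\alpha(\mathfrak E,n)\big)\|\Psi\|\qquad\text{for contact states.} \tag{A.6}$$

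Now let $\Psi\in\mathcal K(\mathfrak E,n)$ be orthogonal to the products of the $\phi^a$. Take an orthonormal basis $(w)$ of $\mathfrak E\ominus\operatorname{span}\phi$. Sharing each product equally among its factors $w$, we can write
$$\Psi=\sum_w\sum_xw_x\Psi_x^w,\qquad\sum_{w,x}\|\Psi_x^w\|^2\le\|\Psi\|^2,$$
where $\Psi^w_x$ does not depend on site $x$. Up to a contact state, we may assume that it does not depend on the sites $x-1,\dots,x+2$. Then
$$w_x\Psi_x^w=(A-i\omega)(B_x\Psi_x^w)-B_x(A-i\omega)\Psi_x^w+B'_x\Psi_x^w+B''_x\Psi_x^w .$$
Sum over $x$ and pair with $U^\perp$. The first and last terms are $\lesssim\mathsf D\|\Psi\|$ by (A.5). In the two middle terms the sites $x$ and $x+1$ are occupied. They sum to contact states, of norm $\lesssim\|\Psi\|$ by (A.1).

Together with (A.4) and (A.6), this proves, for $n\le N$ and a suitable $\mathfrak E'$,
$$\alpha(\mathfrak E,n)\lesssim R\mathsf D+R^{-1/2}\alpha(\mathfrak E',n+2).$$
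Iterate $\lceil1/\varepsilon\rceil$ times and use $\|U^\perp\|\lesssim\lambda^{-1/2}\mathsf D$. ∎

### A.4. Conclusion

Item iii) of Proposition 6.2 follows from Lemma A.2 and Lemma A.1 iii).

For item ii), first let $F\in\mathcal S$ have degree at most $N/2$, and set $\Psi=\mathsf P\mathcal IF$. By Lemma A.1,
$$\lambda\|\Psi\|^2+\mathcal D(\Psi)\lesssim\|F\|_1^2 .$$
We also have $\|(A-i\omega)\Psi\|\lesssim\|F\|_1$. To see this, pair with an element of $\mathcal K(\mathfrak E',N/2+1)$, use skew-symmetry and (A.1) to replace $\Psi$ by $\mathcal IF$, and apply Lemma A.1 i).

Pair the equation $(A-i\omega)U+g=(\lambda-S)U$ with $\Psi$. The right side is $\lesssim\mathsf D\|F\|_1$. By Lemma A.2, the contribution of $U^\perp$ to the left side is $\lesssim R\mathsf D\|F\|_1$. By Lemma A.1, what remains is $\langle F,\mathcal Au+g^\sharp\rangle$, up to an error $\lesssim\mathsf D\|F\|_1$.

It remains to treat vectors $F$ with a particle of momentum larger than $1/R$. On these, $H\ge R^{-2}$. The splitting vertices and the source are bounded using
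$$M^{-1}\sum_p(R^{-2}+p^2)^{-1}\le CR .$$
A merging vertex contributes only if one of the merged particles of $u$ has momentum at least $1/(2R)$, and on smooth vectors it has norm $\lesssim R^{-3/2}$. Hence ii) holds for these $F$ too. ∎

## Appendix B. Proof of Proposition 6.3

We need the dependence of $\mathcal N$ on the degree. Consider vectors of moderate degree at most $m$ with $H_s\le K^2$, where $K\ge\lambda^{2/3}$. Apply the inequality $|g(x)|^2\le C(\theta\|g\|^2+\theta^{-1}\|g'\|^2)$ with $\theta=K/\sqrt m$. It shows that $\|\psi_\pm(x)\|^2\le C\sqrt m\,K$ on such vectors.

Let $F$ and $F'$ lie in dyadic shells $K$ and $K'$ of $H_s^{1/2}$. Writing $\psi=\psi_\pm$,
$$\langle F',\mathcal V^\pm_{\pm\pm}F\rangle=\int\langle\psi^2F',\partial_x\psi\,F\rangle\,dx=-2\int\langle\psi\,\partial_x\psi\,F',\psi F\rangle\,dx .$$
The two expressions give the bound $Cm^{3/4}\min(KK'^{1/2},K'^{3/2})\|F'\|\|F\|$. Schur's test over the shells yields
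$$|\langle F',\mathcal V^\pm_{\pm\pm}F\rangle|\le Cm^{3/4}\|F'\|_W\|F\|_W. \tag{B.1}$$

The operators $\mathsf T_\pm$ leave the heat particles fixed, and these only increase $\lambda$. So Theorem 5.3, (B1) and duality give, for every $F$ of finite degree,
$$\|F\|_W\le\Lambda\|\mathsf T_\pm F\|_{W^*},\qquad\Lambda=C\ell^C, \tag{B.2}$$
where $\Lambda$ does not depend on the degree.

Let $\varpi$ multiply the component of degree $m$ by
$$\exp\Big(-\frac{(m^{1/4}-(n+1)^{1/4})_+}{C_1\Lambda}\Big).$$
By (B.1), $[\mathcal N,\varpi]\varpi^{-1}$ has norm at most $C/(C_1\Lambda)$ from $W$ to $W^*$. For $C_1$ large, (B.2) therefore gives $\|\varpi F\|_W\le2\Lambda\|\varpi\mathsf T_\pm F\|_{W^*}$.

Choose a moderate $n'$ such that $\varpi\le e^{-\ell^2}$ in degrees $m\ge n'$, and apply this inequality to $F_{\le n'}$. The vectors $\mathsf T_\pm F_{\le n'}$ and $(\mathsf T_\pm F)_{\le n'}$ differ only through vertices between the degrees $n'$ and $n'+1$. Hence
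$$\|F_{\le n+1}\|_W\lesssim\|(\mathsf T_\pm F)_{\le n'}\|_{W^*}+\lambda^{10}\|F_{\le n'+1}\|_W. \tag{B.3}$$

Finally, $\mathsf T_\pm-(W\pm i\Omega)$ has norm $\lesssim1$ from $W$ to $W^*$ in moderate degree. Put
$$F'=(W\pm i\Omega)^{-1}(\mathsf T_\pm F)_{\le n'},\qquad\text{so that}\quad\|F'\|_Y\le C\|(\mathsf T_\pm F)_{\le n'}\|_{Y^*}.$$
Applying (B.3) to $F-F'$ shows that $W^*$ may be replaced by $Y^*$ in (B.3). Moreover,
$$\|F_{\le n}\|_Y\le C\|(W\pm i\Omega)F_{\le n}\|_{Y^*}\lesssim\|(\mathsf T_\pm F)_{\le n}\|_{Y^*}+\|F_{\le n+1}\|_W .$$
This completes the proof. ∎

## Appendix C. Proof of Proposition 6.4

We treat the type $+$; the type $-$ is identical. Fix a dyadic $q$ with $\lambda^{2/3}\le q\le2/R$, and put
$$Y_q=q+H^{3/4}+H,\qquad j_k=M^{-1/2}\int e^{ikx}\psi_+^\dagger(x)^2\,dx\ \mathbf 1 .$$
Note that $\|j_k\|_{Y_q^*}\lesssim q^{-1/6}$.

### C.1. Two correctors

**Lemma C.1.** *For $q\le|k|<2q$ there are vectors $\chi_k^1,\chi_k^2$ of total momentum $k$ and moderate degree, and real numbers $\nu_k^1,\nu_k^2$ of modulus $\lesssim1$, with the following properties. Each component of $\chi_k^i$ has at least two particles, all of type $+$ and with $|p|>q^{7/8}$. Moreover*
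$$\|\chi_k^i\|_{Y_q}\lesssim q^{-1/6},\qquad\big\|(ick+\mathcal N-\nu_k^iH)\chi_k^i+j_k\big\|_{Y_q^*}\lesssim q^{-1/6+1/48},$$
$$\operatorname{Re}\langle j_k,\chi_k^1-\chi_k^2\rangle\gtrsim q^{-1/3}.$$

*Proof.* *Step 1: a good frequency.* Work with at least two particles, all of type $+$, and total momentum zero. This subspace reduces $\mathsf T_\pm$, and $\Omega=-\omega$ on it. Define
$$\mathsf K(z)=\langle j_0,(z-\mathcal L)^{-1}j_0\rangle .$$
By (B1), $\mathsf K$ is holomorphic for $\operatorname{Re}z>0$ and has nonnegative real part. It is bounded by $C\lambda^{-1/2}$ on $\operatorname{Re}z\ge\lambda$.

Proposition 6.3 with $n=2$ and the Hahn–Banach theorem give vectors $\chi^1,\chi^2$ of moderate degree such that
$$\mathsf T_-\chi^1=j_0,\qquad\mathsf T_+\chi^2=-j_0,\qquad\|\chi^i\|_Y\lesssim\|j_0\|_{Y^*}\lesssim(\lambda+|\omega|)^{-1/6}. \tag{C.1}$$
The two equations hold up to errors $\lesssim\lambda^9$ in the norm $Y^*$.

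For $|\omega|\le1/\lambda$, Theorem 5.3 shows that $\langle j_0,\chi^1\rangle$ and $-\overline{\langle j_0,\chi^2\rangle}$ both equal $\mathsf K(\lambda+i\omega)+O(\lambda)$. In particular $|\mathsf K(\lambda+i\omega)|\lesssim|\omega|^{-1/3}$ in this range.

For a lower bound, put $\mu=\lambda+q$ and $Q=Q_+(\theta)$ with $\theta\le\mu^{2/3}$. We have
$$Q=(\mu-\mathcal L)^{-1}(\mu+H-\mathcal N)Q,\qquad\|(H-\mathcal N)Q\|_{W_\mu^*}\lesssim\theta\mu^{-1/6}.$$
Pairing with $j_0$ and using Theorem 5.3,
$$\theta^{1/2}\lesssim\mu\|(\mu-\mathcal L^*)^{-1}j_0\|+\theta\mu^{-1/3}.$$
Choose $\theta=\ell^{-C}\mu^{2/3}$ with $C$ large. Then
$$\operatorname{Re}\mathsf K(\mu)\ge\mu\|(\mu-\mathcal L^*)^{-1}j_0\|^2\gtrsim q^{-1/3}.$$

Now $\operatorname{Re}\mathsf K(\mu)$ is the Poisson integral, at height $q$, of $\operatorname{Re}\mathsf K(\lambda+i\omega)$. By the upper bounds, the frequencies with $|\omega|/q\notin[\ell^{-C},\ell^C]$ contribute less than half of it, if $C$ is large. Hence there is $\omega$ with
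$$q\lesssim|\omega|\lesssim q,\qquad\operatorname{Re}\mathsf K(\lambda+i\omega)\gtrsim q^{-1/3}.$$
Since $\mathsf K(\bar z)=\overline{\mathsf K(z)}$, we may take $\omega k<0$.

For this $\omega$, the vectors in (C.1) solve $(-i\omega+\mathcal N\mp H)\chi^i+j_0=0$, up to a relative error $\lesssim\lambda/q\le q^{1/2}$. They also satisfy the required lower bound.

*Step 2: localisation.* Put $D=q^{-5/6}$. Let $\vartheta$ be a bounded function of the *set* of particle positions, with Lipschitz constant $\lesssim1/D$ in each variable. Multiplication by $\vartheta$ has norm $\lesssim1$ in $L^2$ and for the weight $q^{4/3}+H$. By interpolation, the same holds for $Y_q$.

In the formula $\int\langle\psi^2F',\partial_x\psi F\rangle dx$, both kernels are evaluated at the same set of positions. So the commutator of $\vartheta$ with the vertex contains only the term in which the derivative falls on $\vartheta$. That term is
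$$\lesssim D^{-1}\Big(\int\|\psi^2F'\|^2dx\Big)^{1/2}\|F\|\lesssim D^{-1}q^{-1/6}q^{-1/2}\|F'\|_{Y_q}\|F\|_{Y_q}=q^{1/6}\|F'\|_{Y_q}\|F\|_{Y_q}.$$
The commutator with $H$ is $\lesssim D^{-1}q^{-1/2}=q^{1/3}$ in the same norms.

We now modify $\chi^1$ and $\chi^2$ in four steps.

1. Multiply by a cutoff of the diameter of the configuration at scale $D$. This changes neither $j_0$ nor $\langle j_0,\chi^i\rangle$. Since $D\ll M$, the kernels can now be viewed as translation-invariant kernels on the line.
2. Dilate by $\chi_m(x)\mapsto s^{(3-m)/2}\chi_m(x/s)$, where $s^{3/2}=-\omega/(ck)$, and return to the torus. The source and $\mathcal N$ are unchanged. The term $-i\omega$ becomes $ick$, and $H$ becomes $s^{1/2}H$. The overlap with $j_0$ is multiplied by $s^{1/2}$. Norms change by factors $\lesssim1$, because $s^{\pm1}\lesssim1$.
3. Multiply by $e^{ik\min_ix_i}$. This gives total momentum $k$ and source $j_k$, and the commutator estimate applies again.
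4. Delete the components having a particle with $|p|\le q^{7/8}$. With the other variables fixed, each variable is confined to an interval of length $\lesssim D$. So the deleted part has relative size $\lesssim(q^{7/8}D)^{1/2}=q^{1/48}$, in $L^2$ and in $H^1$. By interpolation, applied to the deletion composed with a diameter cutoff, the same holds for $Y_q$. By (B.1), the error in the equation has the same relative size.

The resulting vectors have all the stated properties. ∎

### C.2. Testing the equation

Let $F=\Pi_qF$ have degree at most $n+1$. Its sound particles have $|p|\le q$, its heat particles have $|p|\le q^{9/10}$, and $|\Omega|\le q^{3/2}$ on it. For $i=1,2$, define
$$\Xi^i=\sum_{q\le|k|<2q}\mathrm{i}k\,(\chi_k^i)^\dagger\,\hat\psi_0(k)F,$$
where $\mathrm i=\sqrt{-1}$, and $\chi^\dagger$ is the polynomial in creation operators with $\chi^\dagger\mathbf 1=\chi$. Replacing $\chi_k^i$ by $j_k$ in this formula gives $\mathcal P_q^+F$.

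The created particles and the old ones occupy disjoint momentum ranges. Hence $\Xi^i$ is a sum of orthogonal tensor products, and
$$\|\Xi^i\|_Y\lesssim q^{5/6}\|F\| .$$
On $\Xi^i$, the value of $|\Omega|$ is of exact order $q$. We compute $\mathcal A\Xi^i$ term by term. A term is called *negligible* if its $Y^*$ norm is $\lesssim q^{1/48}q^{5/6}\|F\|$.

*The operator $\mathcal A_0$.* It conserves $\Omega$. By (6.6), each of the following terms is negligible.

- The frequency of the old particles has relative size $q^{1/2}$.
- The splitting of an old particle has squared relative size $\lesssim q^2q^{-1}q^{-1/3}$.
- A merging that involves an old particle has squared relative size $\lesssim\sup_p\,qp^2(q+|p|^{3/2})^{-2}\lesssim q^{1/3}$.

What remains is the action of $\mathrm ick+\mathcal N$ on $\chi_k^i$. By Lemma C.1, it equals $-j_k+\nu_k^iH\chi_k^i$ plus a small error. This error has at most two particles with $|p|\le q^{7/8}$. Its symmetrisation with the old particles therefore costs only a power of the degree, and its contribution is negligible. The term containing $H\chi_k^i$ pairs with $u$ to give at most $\lesssim q^{5/6}\|F\|\|u\|_1$.

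*The operator $\mathcal P$.* We have $\mathcal P\Xi^i=0$. Indeed, $\Pi_{q'}\Xi^i\ne0$ would require $q'\le q^{9/10}$, and then $|\Omega|\le q^{27/20}\ll q$.

*The operator $\mathcal P^*$.* Its output lies in the range of some $\Pi_{q'}$. The merging changes $\Omega$ by an amount of order $q'$, so $q'$ is of order $q$. All sound particles in the output then have momentum $O(q)$. Hence the merged pair must be the whole of $\chi_k^i$, and
$$\mathcal P^*\Xi^i=G^0_{++}\sum_kk^2\langle j_k,\chi_k^i\rangle\,\hat\psi_0^\dagger(k)\hat\psi_0(k)F .$$

*The operator $\mathcal A_1$.* After moving it onto $u$, we apply (6.9).

Let $n'$ exceed the degree of $\Xi^i$ by two, and let $\mathsf R$ denote the right side of Proposition 6.4. Since $\langle u,\mathcal A\Xi^i\rangle=-\langle\mathcal Au,\Xi^i\rangle$, we have shown that, for $i=1,2$,
$$\Big|\langle u,\mathcal P_q^+F\rangle+G^0_{++}\sum_kk^2\langle j_k,\chi_k^i\rangle\langle\hat\psi_0(k)u,\hat\psi_0(k)F\rangle\Big|\lesssim\mathsf R\,q^{5/6}\|F\|. \tag{C.2}$$

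Subtract the two cases and take $F=\Pi_qu_{\le n+1}$. The lower bound of Lemma C.1 gives
$$q^{5/6}\|\Pi_qu_{\le n+1}\|\lesssim\mathsf R. \tag{C.3}$$

Three estimates follow.

- By (6.8) and (C.3), $\|(\mathcal Pu)_{\le n}\|_{Y^*}\lesssim\mathsf R$.
- Outside the range of $\Pi_q$, a heat particle of momentum of order $q$ contributes at most $Cq^{1/6}Y$ to $\Theta$. With (C.3), this gives $\|u_{\le n}\|_\Theta\lesssim\mathsf R$.
- Inserting (C.3) into (C.2) gives $|\langle u,\mathcal P_q^+F\rangle|\lesssim\mathsf Rq^{5/6}\|\Pi_qF\|\lesssim\mathsf R\|F\|_Y$. Summing over $q$ and over the two sound types gives $\|(\mathcal P^*u)_{\le n}\|_{Y^*}\lesssim\mathsf R$. ∎

## Appendix D. Proof of Lemma 6.1 and Lemma 3.1

### D.1. Proof of Lemma 6.1

We first reduce to the line. Let the periodic noise and the noise on the line agree on $[-M/2,M/2]$. Both fundamental solutions dominate the one killed outside that interval. For $|y|\le2D$, the mean of each excess is at most $e^{-M^2/(Ct)}$, by the Gaussian heat kernel bound. By (B3) and Fubini's theorem, the three integrals on the line exceed $e^{-Ct}/2$ with probability tending to one. Since $M\gg t$, it suffices to treat the line.

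For $s\in\mathbb R$, let
$$\mathfrak h_s(y)=\log\int Z_t(y,x)e^{\mathsf B(x)+sx}\,dx .$$
By shear invariance and (B3), $\mathfrak h_s$ has the increments of a Brownian motion with drift $s$. By (B2), $\mathfrak h_s-\mathfrak h_{s'}$ is nondecreasing when $s>s'$.

Take $s=\ell t^{-1/3}=\ell^{-1}D^{-1/2}$. The oscillation of $\mathfrak h_{\pm s}-\mathfrak h_0$ on $[-2D,2D]$ then has mean $4sD=o(\sqrt D)$.

Shear invariance also shows that $\mathfrak h_{\pm s}(0)-s^2t$ has the law of $\mathfrak h_0(\pm2st)$. By (B3), the latter differs from $\mathbb E\mathfrak h_0(0)$ by $O(\sqrt\ell\,t^{1/3})$ in probability. Since $s^2t=\ell^2t^{1/3}$, with probability tending to one,
$$e^{\mathfrak h_0}\le\tfrac12e^{\mathfrak h_{\pm s}}\quad\text{on }[-2D,2D].$$

On this event, at least half of the integral defining $e^{\mathfrak h_{-s}(y)}$ comes from $x\le0$. The monotonicity in (B2) then gives
$$\frac{\int_D^{D+d}Z_t(y,0)\,dy}{\int_0^dZ_t(y,0)\,dy}\ \ge\ \frac12\,\frac{\int_D^{D+d}e^{\mathfrak h_{-s}(y)}\,dy}{\int_0^de^{\mathfrak h_{-s}(y)}\,dy}.$$
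The corresponding inequality at $-D$ holds with $\mathfrak h_s$.

The logarithms of the two right sides equal $\mathfrak h_0(\pm D)-\mathfrak h_0(0)+o(\sqrt D)$ in probability, because $d=o(D)$. These two increments are independent centred Gaussians of variance $G^2D$. Both exceed $(B+1)\sqrt D$ with a fixed positive probability. ∎

### D.2. Proof of Lemma 3.1

Take two rings containing $[-n,n]$, and give them the same initial data and exchange clocks on that interval. Let $t\le n^{1/4}$.

By stationarity, every moment of $\sup_{s\le t}(|r_x(s)|+|p_x(s)|)$ is at most $C(1+t)$. So, outside an event of probability $O(n^{-100})$, all coordinates in $[-n,n]$ remain below $n^{1/(2\deg V)}$ in both systems up to time $t$.

Until this bound fails, $|V''|\le Cn^{1/2}$. The weighted distance
$$\Delta=\sum_{|x|<n}e^{-|x|}\big(|r_x-r'_x|+|p_x-p'_x|\big)$$
then has drift, exchanges included, at most $Cn^{1/2}(\Delta+e^{-n})$. Gronwall's lemma bounds the mean of the stopped process by $Ce^{Cn^{3/4}-n}$. Hence the two values of $w_0(t)$ differ by $O(n^{-20})$ in $L^2$.

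In particular, $w_0(t)$ is within $O(n^{-20})$ of a function of the data and clocks in $[-n,n]$. It follows that the space-time correlations converge as $M\to\infty$, with error $O(M^{-20})$ when $M\ge C(1+t)^4$. They are also $O(|x|^{-20})$ for $|x|\ge C(1+t)^4$.

Summing over $x$ and using $|k-k'|\le\pi/M$ proves the estimate when $M\ge C(1+t)^4$. For smaller $M$ it follows from the uniform bound $|C^M_w|\le\|w[k]\|^2\le C$. ∎

## References

[ACQ11] G. Amir, I. Corwin, J. Quastel, Probability distribution of the free energy of the continuum directed random polymer in 1+1 dimensions. *Comm. Pure Appl. Math.* 64 (2011).

[B93] J. Bourgain, Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations. *Geom. Funct. Anal.* 3 (1993).

[BBO09] G. Basile, C. Bernardin, S. Olla, Thermal conductivity for a momentum conservative model. *Comm. Math. Phys.* 287 (2009).

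[BG14] C. Bernardin, P. Gonçalves, Anomalous fluctuations for a perturbed Hamiltonian system with exponential interactions. *Comm. Math. Phys.* 325 (2014).

[BG97] L. Bertini, G. Giacomin, Stochastic Burgers and KPZ equations from particle systems. *Comm. Math. Phys.* 183 (1997).

[BGJS18] C. Bernardin, P. Gonçalves, M. Jara, M. Simon, Nonlinear perturbation of a noisy Hamiltonian lattice field model: universality persistence. *Comm. Math. Phys.* 361 (2018).

[BQS11] M. Balázs, J. Quastel, T. Seppäläinen, Fluctuation exponent of the KPZ/stochastic Burgers equation. *J. Amer. Math. Soc.* 24 (2011).

[BS10] M. Balázs, T. Seppäläinen, Order of current variance and diffusivity in the asymmetric simple exclusion process. *Ann. of Math.* 171 (2010).

[C22] G. Cane, Superdiffusion transition for a phonon Boltzmann equation. arXiv:2201.03373.

[CP15] E. Cator, L. Pimentel, On the local fluctuations of last-passage percolation models. *Stochastic Process. Appl.* 125 (2015).

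[D22] B. Doyon, Diffusion and superdiffusion from hydrodynamic projections. *J. Stat. Phys.* 186 (2022).

[DS93] P. Diaconis, L. Saloff-Coste, Comparison techniques for random walk on finite groups. *Ann. Probab.* 21 (1993).

[GH23] P. Gonçalves, K. Hayashi, Derivation of anomalous behavior from interacting oscillators in the high-temperature regime. *Comm. Math. Phys.* 403 (2023).

[GJ13] M. Gubinelli, M. Jara, Regularization by noise and stochastic Burgers equations. *Stoch. Partial Differ. Equ. Anal. Comput.* 1 (2013).

[GP18] M. Gubinelli, N. Perkowski, Energy solutions of KPZ are unique. *J. Amer. Math. Soc.* 31 (2018).

[GP20] M. Gubinelli, N. Perkowski, The infinitesimal generator of the stochastic Burgers equation. *Probab. Theory Related Fields* 178 (2020).

[HO25] K. Hayashi, S. Olla, Nonlinear fluctuations for a chain of weakly anharmonic oscillators with stochastic perturbation. arXiv:2510.12922.

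[JKO09] M. Jara, T. Komorowski, S. Olla, Limit theorems for additive functionals of a Markov chain. *Ann. Appl. Probab.* 19 (2009).

[JKO15] M. Jara, T. Komorowski, S. Olla, Superdiffusion of energy in a chain of harmonic oscillators with noise. *Comm. Math. Phys.* 339 (2015).

[KM59] S. Karlin, J. McGregor, Coincidence probabilities. *Pacific J. Math.* 9 (1959).

[LLP26] S. Lepri, R. Livi, A. Politi, Anomalous transport in the Fermi-Pasta-Ulam-Tsingou model: a review and open problems. arXiv:2602.15512.

[LQSY04] C. Landim, J. Quastel, M. Salmhofer, H.-T. Yau, Superdiffusivity of asymmetric exclusion process in dimensions one and two. *Comm. Math. Phys.* 244 (2004).

[MS15] C. Mendl, H. Spohn, Current fluctuations for anharmonic chains in thermal equilibrium. *J. Stat. Mech.* (2015), P03007.

[NR02] O. Narayan, S. Ramaswamy, Anomalous heat conduction in one-dimensional momentum-conserving systems. *Phys. Rev. Lett.* 89 (2002).

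[QV07] J. Quastel, B. Valkó, $t^{1/3}$ superdiffusivity of finite-range asymmetric exclusion processes on $\mathbb Z$. *Comm. Math. Phys.* 273 (2007).

[S14] H. Spohn, Nonlinear fluctuating hydrodynamics for anharmonic chains. *J. Stat. Phys.* 154 (2014).

[SS22] D. Schmid, A. Sly, Mixing times for the TASEP on the circle. Preprint (2022).

[SSS19] K. Saito, M. Sasada, H. Suda, 5/6-superdiffusion of energy for coupled charged harmonic oscillators in a magnetic field. *Comm. Math. Phys.* 372 (2019).

[vB12] H. van Beijeren, Exact results for anomalous transport in one-dimensional Hamiltonian systems. *Phys. Rev. Lett.* 108 (2012).
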